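# Lipschitz and smooth calibrations in codimension one

Claude

*Autonomous unpublished manuscript*

**Abstract.** On a closed oriented Riemannian manifold of dimension $n\le 7$, every cohomology class of degree $n-1$ has a Lipschitz representative of least comass, and every homologically area-minimizing hypersurface has a $C^\infty$ calibration. In the first statement, Lipschitz cannot be improved to $C^1$. In higher dimensions we construct calibrations that are locally Lipschitz off a closed set of dimension at most $n-8$, at every point of which discontinuity is unavoidable.

## 1. Introduction

Let $(M^n,g)$ be a smooth, closed, connected, oriented Riemannian manifold, $n\ge2$. We identify a vector field $Y$ with the $(n-1)$-form $\iota_Y\mathrm{vol}$, and we identify 1-forms with vector fields using $g$. A *calibration* is a measurable field with $\operatorname{div}Y=0$ and $|Y|\le1$.

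A divergence-free field has a class $[Y]\in H^{n-1}(M;\mathbb R)=H^1(M;\mathbb R)^*$, given by $[\alpha]\mapsto\int_M Y\cdot\alpha$. The comass norm of a class is
$$\|\rho\|=\inf\{\|Y\|_\infty:[Y]=\rho\}.$$

Federer [13] proved that this infimum is attained, and that every homologically area-minimizing hypersurface is calibrated. His calibrations are only measurable. This leaves two questions.

1. Does every class of norm one contain a continuous calibration?
2. When there is a smooth area-minimizing hypersurface, what is the best regularity of its calibrations? This is a question of M. Freedman, recorded in [15].

### Previous results

Bangert and Cui [4] constructed calibrated laminations assuming that a continuous comass minimizer exists. For $n=2$, Question 1 belongs to weak KAM theory: Fathi and Siconolfi [12] give continuous calibrations, and Bernard [5] gives Lipschitz ones. Backus [2] lists $n=2$ and Ricci-flat manifolds as the known cases, and writes that a positive answer in general "seems unlikely". His theory of the canonical calibrated lamination [3] therefore uses measurable forms. Chambolle, Goldman and Novaga [9] obtained results on Lebesgue points of calibrating fields.

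For Question 2, Auer and Bangert [1, Theorem 4.2] showed that a calibration is discontinuous at every singular point of a hypersurface that it calibrates. Liu [15] used this to construct, for $n\ge8$, classes having a smooth minimizer but no continuous calibration. Zhang [21] constructs smooth calibrations when one is allowed to change the metric.

### New results

**Theorem 1.** *Let $\|\rho\|=1$. Exactly one calibration $X$ in $\rho$ maximizes $\int_M\sqrt{1-|X|^2}$. There is a closed set $S\subset M$ with the following properties.*

*(a) If $n\le7$, then $S=\emptyset$ and $X$ is Lipschitz, with $\|\nabla X\|_\infty\le C(M,g)$.*

*(b) If $n\ge8$, then $\dim_H S\le n-8$ and $X$ is locally Lipschitz on $M\setminus S$. No calibration in $\rho$ is continuous at any point of $S$.*

*(c) $X$ is smooth outside the closed set $\Lambda_\rho=S\cup\{x\notin S:|X(x)|=1\}$. A point $x$ belongs to $\Lambda_\rho$ if and only if it lies on the boundary of a set that is calibrated near $x$ by every calibration in $\rho$.*

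For $0\ne\sigma\in H_{n-1}(M;\mathbb Z)$, a *minimizer* is an integral cycle of least mass in $\sigma$. It is *smooth* if its support is a smooth embedded hypersurface; multiplicities are allowed. Let $\Lambda$ be the union of the supports of all minimizers. A *calibration of $\sigma$* is a calibration that calibrates one, and hence all, of them.

**Theorem 2.** *(a) The class $\sigma$ has a $C^\infty$ calibration if and only if all its minimizers are smooth. The calibration can then be chosen with $|X|<1$ off $\Lambda$. In particular, for $n\le7$, every homologically area-minimizing hypersurface has a $C^\infty$ calibration.*

*(b) In every dimension, $\sigma$ has a calibration that is locally Lipschitz outside the union of the singular sets of its minimizers.*

No uniqueness or nondegeneracy of minimizers is assumed. The "only if" part of (a) is the result of [1] quoted above. Section 6 shows that Theorem 1(a) is sharp and gives a version on Euclidean domains.

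### Method

The starting point is the principle of Moradifam [16]: convex duality for an anisotropic least gradient functional produces one divergence-free field that governs all minimizers at once. We use it in two ways.

For Theorem 1, we select the dual field by a strictly concave problem. The corresponding primal equation is the minimal surface equation in $M\times\mathbb R$. The field becomes the horizontal part of the normal to a minimal foliation, and this gives its regularity.

For Theorem 2, we construct a field $Y_0$ that calibrates near $\Lambda$. We then correct it by duality for the anisotropic integrand $|\xi|-Y_0(x)\cdot\xi$.

Several ingredients adapt known ideas. The use of Harnack's inequality to control the normal of a minimal foliation goes back to Solomon [19]. Curvature estimates for Euclidean minimal graphs with $n\le7$ are due to Simon [17]. Limits of subgraphs are Miranda's generalized solutions [14]. Our dimension estimate follows the treatment of families of disjoint minimizers by Chodosh, Mantoulidis and Schulze [10].

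## 2. Preliminaries

A set is *minimizing* in an open set if it minimizes perimeter under compactly supported changes. We write $\partial E$ for the support of $D\chi_E$. We use the following standard results.

**(F1) Compactness and regularity** [11, 14]. Minimizing sets in a Riemannian $d$-manifold are compact in $L^1_{\rm loc}$, also under smooth convergence of metrics. Along a convergent sequence, the boundaries converge locally in Hausdorff distance, and smoothly near regular points of the limit. Blow-ups at boundary points are minimizing cones. A point is regular if and only if some blow-up is a half-space. The singular set is empty for $d\le7$, and has dimension at most $d-8$ otherwise.

**(F2) Maximum principle and connectedness.** Two nested minimizing sets with a common boundary point coincide near that point [18]. The regular part of a minimizing boundary in all of $\mathbb R^d$ is connected [7].

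**(F3) Interior gradient estimate** [6, 20]. Suppose that $u$ solves the minimal surface equation
$$\operatorname{div}\frac{\nabla u}{\sqrt{1+|\nabla u|^2}}=0\tag{1}$$
on a small geodesic ball, and $|u|\le K$. On smaller balls, $\nabla u$ is bounded in terms of $K$ and the geometry. By elliptic regularity, so are all higher derivatives.

Let $Y$ be a calibration on an open set and let $v\in BV_{\rm loc}$. Smooth approximation of $v$ shows that $\operatorname{div}(vY)$ is a measure with $|\operatorname{div}(vY)|\le|Dv|$. This is Anzellotti's pairing, and it equals $Y\cdot Dv$ when $Y$ is continuous. Define the *defect*
$$\mu_v=|Dv|-\operatorname{div}(vY)\ge0,\qquad \mu_E=\mu_{\chi_E}.$$
We say that $Y$ *calibrates* $v$ if $\mu_v=0$. Calibrated sets are minimizing. For test functions $\eta\ge0$,
$$\int\eta\,d\mu_v=\int\eta\,|Dv|+\int v\,Y\cdot\nabla\eta .$$
Hence the defect of an open set is lower semicontinuous under $L^1_{\rm loc}$ convergence of $v$.

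We regard an integral $(n-1)$-cycle $T$ as a vector measure. Locally $T=Dh$ with $h$ an integer-valued $BV$ function. The integral cycles homologous to $T$ are the $T+Dv$ with $v\in BV(M)$ integer-valued. We write $\mathbf M(T)=|T|(M)$ and identify $\sigma$ with its Poincaré dual.

**(F4) Homological minimizers** [11, 13]. Let $m>0$ be the least mass in $\sigma$. There is a calibration with $[Y](\sigma)=m$. Every such calibration calibrates the local primitives $h$ of every minimizer $T$, and their superlevel sets. Locally, $\operatorname{spt}T$ is the union of the boundaries of these sets. If metrics $g_k$ converge smoothly to $g$, then $g_k$-minimizers subconverge to a $g$-minimizer, with Hausdorff convergence of supports. In particular, $\Lambda$ is compact.

**Lemma 1.** *Let $Y$ be a calibration.*

*(i) If $Y$ calibrates $E_1$ and $E_2$, and $p\in\partial E_1\cap\partial E_2$, then $E_1=E_2$ near $p$.*

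*(ii) (Auer–Bangert.) If $Y$ calibrates $E$ and is continuous at $p\in\partial E$, then $p$ is regular.*

*Proof.* (i) Submodularity of perimeter gives
$$\mu_{E_1\cap E_2}+\mu_{E_1\cup E_2}\le\mu_{E_1}+\mu_{E_2}=0.$$
So the intersection and the union are minimizing. If $p$ lies on the boundary of either, apply (F2) twice. Otherwise $E_2$ is the complement of $E_1$ near $p$. Then $0=\mu_{E_1}+\mu_{E_2}=2|D\chi_{E_1}|$ near $p$, which is false.

(ii) By lower semicontinuity, a blow-up at $p$ is calibrated by the constant vector $Y(p)$. It therefore has constant normal and is a half-space. ∎

## 3. Minimal graphs

For a smooth closed 1-form $\alpha$, put $W=\sqrt{1+|\alpha|^2}$ and $X_\alpha=\alpha/W$.

**Lemma 2.** *If $\|\rho\|<1$, there is a smooth closed 1-form $\alpha$ with $\operatorname{div}X_\alpha=0$ and $[X_\alpha]=\rho$.*

*Proof.* We first solve $\operatorname{div}X_\alpha=0$ in a given class $c\in H^1(M;\mathbb R)$. Let $\alpha_0$ be its harmonic representative. We apply the continuity method to $\alpha=\tau\alpha_0+dv$, $0\le\tau\le1$, starting from $v=0$.

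The linearization in $v$ is an elliptic operator in divergence form without lower-order terms. It is an isomorphism from $C^{2,1/2}/\mathbb R$ onto the functions of mean zero in $C^{0,1/2}$. This gives openness. By (F3), applied to local primitives of $\alpha$, closedness follows from a bound on $\operatorname{osc}v$.

Normalize $v$ to have median zero, and let $K=\sup|\alpha_0|$. Since $X_\alpha\cdot\alpha\ge|\alpha|-1$,
$$|dv|\le X_\alpha\cdot dv+1+2K.$$
For $k\ge0$, testing the equation with $(v-k)_+$ gives
$$\int_{\{v>k\}}|dv|\le(1+2K)\,|\{v>k\}|.$$
Put $y(k)=\int(v-k)_+$. The Sobolev and Hölder inequalities give
$$y(k)\le C|\{v>k\}|^{1+1/n}=C(-y'(k))^{1+1/n}.$$
Thus $y(0)\le C$, and $(y^{1/(n+1)})'\le-1/C$ as long as $y>0$. Hence $v\le C$. The lower bound is proved in the same way.

So each $c$ contains a solution $\alpha_c$. It is unique by strict convexity, and smooth in $c$ by the implicit function theorem. The function $\mathcal A(c)=\int\sqrt{1+|\alpha_c|^2}$ has differential $[X_{\alpha_c}]$. Moreover,
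$$\mathcal A(c)-\rho(c)\ge(1-\|\rho\|)\int|\alpha_c|.$$
By Poincaré duality, the right side tends to infinity with $c$. At a minimum of $\mathcal A-\rho$ we have $[X_{\alpha_c}]=\rho$. ∎

Now let $u$ solve (1) on a small ball $B$, and put $\theta=1/W$. On $B\times\mathbb R$, with vertical coordinate $t$, the field
$$N=(X_{du},-\theta)$$
has length one, is divergence-free, and is independent of $t$. It is the inner normal of each subgraph $\{t<u+s\}$, so these subgraphs are minimizing. Let $\kappa_u(x)$ be the norm of the second fundamental form $A$ of the graph above $x$.

**Lemma 3.** *If $\kappa_u\le K$ on $B_r(x)\subset B$, then $|\nabla X_{du}|(x)\le C(g,r,K)$. The constant is independent of the size of $\nabla u$.*

*Proof.* Let $G$ be the graph. Derivatives of $N$ tangent to $G$ are bounded by $K$. For the normal derivative, write $\partial_t=\partial_t^\top-\theta N$. Since $\nabla_{\partial_t}N=0$ and the shape operator is symmetric,
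$$\theta\,\nabla_NN=\nabla_{\partial_t^\top}N=-\nabla^G\theta .\tag{2}$$
The field $\partial_t$ is Killing, so the positive function $\theta=-N\cdot\partial_t$ satisfies the Jacobi equation
$$\Delta_G\theta+\big(|A|^2+\operatorname{Ric}(N,N)\big)\theta=0.\tag{3}$$

By the curvature bound and minimality, an intrinsic ball of definite radius about $(x,u(x))$ is a graph over its tangent plane, with uniform bounds on all derivatives. Harnack's inequality and the Schauder estimate for (3) give $|\nabla^G\theta|\le C\theta$ at its center. By (2), $|\nabla_NN|\le C$. ∎

**Lemma 4.** *Let $C,C'\subset\mathbb R^d$ be minimizing cones, both singular at their vertex $0$. If $C\subset C'+y$, then $C=C'$, and $C$ is invariant under translation along $\mathbb Ry$.*

*Proof.* Dilation gives $C\subset C'+sy$ for all $s>0$. Hence $C\subset C'$, and $C=C'$ by (F2). If $\nu$ is the inner normal, it follows that $\psi=-y\cdot\nu\ge0$.

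The function $\psi$ is a Jacobi field, homogeneous of degree zero. So $\Delta\psi=-|A|^2\psi$ on the regular part of the link of $\partial C$. Testing with $\eta^2/(1+\psi)$, where $\eta$ has compact support in that regular part, gives
$$\int\eta^2\frac{|A|^2\psi}{1+\psi}\le\int|\nabla\eta|^2 .$$
The link has Euclidean upper volume bounds, and its singular set has codimension at least seven in it. We can therefore let $\eta\to1$ with $\int|\nabla\eta|^2\to0$. Thus $|A|^2\psi=0$.

On the connected regular part of $\partial C$, either $\psi>0$ or $\psi\equiv0$. In the first case $\partial C$ would be a hyperplane. Hence $y\cdot D\chi_C=0$. ∎

**Lemma 5.** *Let $u_j$ solve (1) on $B$, let $x_j\to x\in B$, and suppose $\kappa_{u_j}(x_j)\to\infty$. Let $E$ be a subsequential limit of the sets $\{t<u_j-u_j(x_j)\}$. Then $(x,0)$ is a singular point of $\partial E$, and every blow-up there is invariant under vertical translation. In particular, $n\ge8$.*

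*Proof.* By (F1), $(x,0)$ belongs to $\partial E$ and is not regular. We have $E\subset E+s\partial_t$ for all $s>0$. So every blow-up $C$ satisfies $C\subset C+\partial_t$, and Lemma 4 applies. The singular set of $C\subset\mathbb R^{n+1}$ then contains a line, which forces $1\le(n+1)-8$. ∎

Lemmas 3 and 5 give a universal estimate. If $n\le7$ and $B'\Subset B$, every solution of (1) on $B$ satisfies
$$\sup_{B'}|\nabla X_{du}|\le C(g,B',B).\tag{4}$$

## 4. Proof of Theorem 1

### Step 1. Construction of $X$ and $S$

Choose $0<\lambda_j\uparrow1$. Let $\alpha_j$ be given by Lemma 2 for the class $\lambda_j\rho$. Write $W_j$, $X_j$, $\kappa_j$ for the associated quantities. The function $\kappa_j$ is globally defined, because local primitives of $\alpha_j$ differ by constants.

Pass to a subsequence such that $X_j$ converges weak-* to a field $X$, and such that $\sup_B\kappa_j$ converges in $[0,\infty]$ for every ball $B$ in a countable basis. Then $X$ is a calibration in $\rho$.

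Let $S$ be the complement of the union of the balls for which this limit is finite. It is closed. For every $x\in S$ there are points
$$x_j\to x\quad\text{with}\quad\kappa_j(x_j)\to\infty.\tag{5}$$

By Lemma 3, $X_j\to X$ locally uniformly on $M\setminus S$, and $X$ is locally Lipschitz there. Lemma 5 and (4) prove (a). On $M\setminus\Lambda_\rho$ the forms $\alpha_j$ are locally uniformly bounded, so $X$ is smooth there by (F3).

### Step 2. The dimension of $S$

Let $n\ge8$. Work in a coordinate ball $B$, with $\alpha_j=du_j$, and fix a compact set $Q\subset B$. Fix a nonprincipal ultrafilter on $\mathbb N$. For $x\in S\cap Q$, choose points as in (5). Let $E_x$ be the $L^1_{\rm loc}$ limit of $\{t<u_j-u_j(x_j)\}$ along the ultrafilter.

Lemma 5 applies to each $E_x$. Any two of the sets $E_x$ are nested, because the approximating subgraphs are nested for every $j$.

Let $\mathcal C_x$ be the set of singular, vertically invariant cones that minimize for the constant metric $g_x+dt^2$. Put $E_{x,r}=(E_x-(x,0))/r$. Fix a metric inducing $L^1_{\rm loc}$ convergence of subsets of $\mathbb R^{n+1}$, and define
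$$S_{\varepsilon,k}=\{x\in S\cap Q:\operatorname{dist}(E_{x,r},\mathcal C_x)<\varepsilon\ \text{ for all }0<r<1/k\}.$$
By Lemma 5, $\bigcup_kS_{\varepsilon,k}=S\cap Q$ for every $\varepsilon>0$.

*Claim.* For each $\delta>0$ there is $\varepsilon>0$ with the following property. If $x\in S_{\varepsilon,k}$ and $r<\min(\varepsilon,1/k)$, then $S_{\varepsilon,k}\cap B_r(x)$ lies within distance $\delta r$ of an affine subspace of dimension at most $n-8$.

Suppose this fails for $\varepsilon_i\to0$, with data $k_i,p_i,r_i$. By (F1) we may assume $p_i\to p$ and $E_{p_i,r_i}\to C\in\mathcal C_p$. The translations preserving $C$ form a linear subspace of its singular set, and include $\partial_t$. This subspace is therefore $V\times\mathbb R$, with $\dim V\le n-8$.

By assumption there are points $z_i\in S_{\varepsilon_i,k_i}\cap B_{r_i}(p_i)$ at distance at least $\delta r_i$ from $p_i+V$. After passing to a subsequence,
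$$(z_i-p_i)/r_i\to y\notin V,\qquad E_{z_i,r_i}\to C'\in\mathcal C_p.$$
The sets $C$ and $C'+(y,0)$ are nested. Lemma 4 gives $y\in V$, a contradiction. This proves the claim.

Consequently $S_{\varepsilon,k}\cap B_r(x)$ is covered by at most $C_n\delta^{8-n}$ balls of radius $4\delta r$ with centers in $S_{\varepsilon,k}$. Given $s>n-8$, choose $\delta<1/8$ with $C_n\delta^{8-n}(4\delta)^s\le\frac12$. Iterating the covering gives $\mathcal H^s(S_{\varepsilon,k})=0$ for all $k$. Hence $\dim_HS\le n-8$.

### Step 3. Comparison with other calibrations

Let $Y$ be any calibration in $\rho$. For $|Z|\le1$, the Cauchy–Schwarz inequality gives
$$\sqrt{1-|Z|^2}\le W_j-\alpha_j\cdot Z,$$
with equality for $Z=X_j$. Since $[\lambda_jY]=[X_j]$, it follows that
$$\int\sqrt{1-\lambda_j^2|Y|^2}\le\int\sqrt{1-|X_j|^2}.$$
The set $S$ is null, so $X_j\to X$ almost everywhere. Thus $X$ is a maximizer. It is unique by strict concavity.

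Also $\int\alpha_j\cdot Y=\lambda_j^{-1}\int\alpha_j\cdot X_j\ge\int(W_j-W_j^{-1})$. This gives the uniform bound
$$\int_M(W_j-\alpha_j\cdot Y)\le\operatorname{vol}(M).\tag{6}$$

### Step 4. Limits at points of $\Lambda_\rho$ are vertical

Fix $x\in\Lambda_\rho$. If $x\in S$, choose $x_j$ as in (5). Otherwise take $x_j=x$, so that $|\alpha_j(x_j)|\to\infty$. On a ball $B$ about $x$, write $\alpha_j=du_j$ with $u_j(x_j)=0$. Pass to a subsequence such that $E_j=\{t<u_j\}$ converges to a set $E$. Then $(x,0)\in\partial E$.

At least one of the points $(x,\pm1)$ belongs to $\partial E$. Otherwise, by Hausdorff convergence, $u_j$ omits the values $\pm1$ on a fixed ball about $x$ for large $j$. Then $|u_j|<1$ on that ball, and (F3) contradicts the choice of $x_j$.

So $E$ and one of $E\pm\partial_t$ are nested minimizing sets with the common boundary point $(x,0)$. By (F2) they agree near that point, and so do all intermediate translates. Therefore
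$$E=F\times\mathbb R\quad\text{near }(x,0)$$
for a set $F$ with $x\in\partial F$. If $x\in S$, then $F$ is singular at $x$ by Lemma 5.

### Step 5. Every calibration in $\rho$ calibrates $F$

Regard $Y$ as a horizontal calibration on $B\times\mathbb R$. For a test function $\eta$, test $\operatorname{div}Y=0$ against $z\mapsto\int_{-\infty}^{u_j(z)}\eta(z,t)\,dt$. This gives
$$\int\eta\,d\mu_{E_j}=\int_B\eta(z,u_j(z))\,(W_j-\alpha_j\cdot Y).$$
By (6) and lower semicontinuity,
$$\mu_E(B\times\mathbb R)\le\operatorname{vol}(M).\tag{7}$$

Let $\nu$ be the inner normal on the regular part of $\partial E$. The Jacobi field $-\nu\cdot\partial_t$ is nonnegative, so on each component it is positive or identically zero. Let $\Gamma$ be the union of the components on which it vanishes.

The boundary of the $n$-current defined by $\Gamma$ is a locally flat $(n-1)$-chain supported in the singular set of $\partial E$. That set is $\mathcal H^{n-1}$-null, so this boundary vanishes [11, 4.1.20]. As $B\times\mathbb R$ is contractible,
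$$\nu\,\mathcal H^n|_\Gamma=Dv$$
for some $v\in BV_{\rm loc}(B\times\mathbb R)$. By the definition of $\Gamma$, the function $v$ is independent of $t$.

Since $|D\chi_E|=|Dv|+|D(\chi_E-v)|$, we have $\mu_E=\mu_v+\mu_{\chi_E-v}\ge\mu_v$. Thus $\mu_v$ is finite by (7). It is also invariant under vertical translation, so $\mu_v=0$. Near $(x,0)$ we have $Dv=D\chi_E$. Hence $Y$ calibrates $F$ on a neighborhood of $x$ that does not depend on $Y$.

If $x\in S$, Lemma 1(ii) now shows that $Y$ is discontinuous at $x$. This completes (b). Finally, near a point outside $\Lambda_\rho$ we have $|X|<1$, so $X$ calibrates no boundary through that point. This completes (c). ∎

## 5. Proof of Theorem 2

### Part (b)

Let $0\le\psi\le1$ be smooth, with compact support in $M\setminus\Lambda$. Consider the metrics $(1-\varepsilon\psi)^{2/(n-1)}g$. By (F4), their minimizers avoid $\operatorname{spt}\psi$ for small $\varepsilon>0$. The least mass is then still $m$. Applying (F4) in this metric gives a closed form whose associated field for $g$ is a calibration of $\sigma$, with length at most $1-\varepsilon\psi$.

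A countable convex combination of such fields is a calibration $Y$ of $\sigma$ whose length is locally bounded away from $1$ on $M\setminus\Lambda$. Let $\rho=[Y]$. Since $\rho(\sigma)=m$, we have $\|\rho\|=1$. The field $X$ of Theorem 1 calibrates $\sigma$, and Theorem 1(c) gives $S\subset\Lambda_\rho\subset\Lambda$.

Let $x\in S$. Then $x$ lies on the boundary of a superlevel set of a local primitive of some minimizer $T$. By Lemma 1(i), this set agrees near $x$ with the singular set-with-boundary $F$ constructed in Section 4. So $x$ is a singular point of $T$. This proves (b).

### Part (a)

Necessity is [1, Theorem 4.2]. Assume from now on that all minimizers are smooth. A *leaf* is a connected component of the support of a minimizer. By (F4) and Lemma 1(i), two leaves that meet coincide, together with their orientations. So $\Lambda$ carries a well-defined unit normal $\nu$.

The first lemma is the usual coarea argument in codimension one; compare [13].

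**Lemma 6.** *If $T_0$ is a minimizer and $v\in BV(M)$ is real-valued, then $\mathbf M(T_0+Dv)\ge m$. If equality holds, then $T_0+Dv$ is supported in $\Lambda$.*

*Proof.* Locally $T_0=Dh$ with $h$ integer-valued, and $h+\lfloor v+s\rfloor=\lfloor h+v+s\rfloor$. The coarea formula gives the identity of measures
$$|T_0+Dv|=\int_0^1\big|T_0+D\lfloor v+s\rfloor\big|\,ds .$$
Almost every cycle on the right is an integral cycle in $\sigma$. In the case of equality, almost every one is a minimizer. ∎

**Lemma 7.** *Let $\Sigma_k$ and $\Sigma$ be leaves, and let $p_k\in\Sigma_k$ converge to $p\in\Sigma$. For large $k$, $\Sigma_k$ is the normal graph over $\Sigma$ of a function $w_k$, and $w_k\to0$ smoothly.*

*Proof.* It suffices to argue along subsequences. By (F4), minimizers containing $\Sigma_k$ converge to a minimizer whose support contains $p$, and hence has $\Sigma$ as a component. Being connected, the $\Sigma_k$ lie in shrinking neighborhoods of $\Sigma$.

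Suppose $q_k\in\Sigma_k$ and $q_k\to q$. In a fixed small ball about $q$, the point $q_k$ lies on the boundary of a minimizing superlevel set. These sets subconverge to a set whose boundary contains $q$ and is contained in $\Sigma$. That boundary is regular, so the convergence is smooth by (F1).

Thus the normal projection $\Sigma_k\to\Sigma$ is a covering whose local sheets converge smoothly to $\Sigma$. Since $\Sigma_k$ is embedded and $\Sigma$ is two-sided, the sheets are globally ordered by height. Connectedness leaves only one sheet. ∎

**Lemma 8.** *Each leaf $\Sigma$ has a neighborhood $U\cong\Sigma\times(-\varepsilon,\varepsilon)$ in which $\Lambda=\Sigma\times K$ for a relatively closed set $K\ni0$. On $U$ there is a smooth divergence-free field $Y$, with $Y=\nu$ on $\Lambda$ and $|Y|<1$ off $\Lambda$.*

*Proof.* We use a Lyapunov–Schmidt foliation. Take Fermi coordinates $(x,s)$ about $\Sigma$, and let $\omega$ be the volume form of $\Sigma$. Define $\mathcal M(w)$ by writing the first variation of the area of the graph $s=w(x)$ as $\int_\Sigma\mathcal M(w)\,\delta w\,\omega$.

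The linearization $L$ of $\mathcal M$ at $0$ is the stability operator, and $L\ge0$. Let $\phi>0$ be its first eigenfunction, with $\int\phi^2\omega=1$. The first eigenvalue is simple, so $L$ is invertible on $\phi^\perp$. By the implicit function theorem, the $C^{2,1/2}$-small solutions of $\mathcal M(w)\in\mathbb R\phi$ form a curve
$$w_t=t\phi+\psi_t,\qquad \psi_t\perp\phi,\qquad\psi_0=\dot\psi_0=0 .$$
It is smooth in $(x,t)$ by elliptic regularity. For small $t$ we have $\dot w_t>0$, so the graphs $\Sigma_t$ foliate a neighborhood $U$. We use $(x,t)$ as coordinates on $U$.

Put
$$a(t)=\operatorname{area}\Sigma_t-\operatorname{area}\Sigma,\qquad\gamma_t=\phi\,\dot w_t\,\omega .$$
Then $\gamma_t>0$ and $\int_\Sigma\gamma_t=1$. It follows that $\mathcal M(w_t)=a'(t)\phi$.

Replacing $\Sigma$ by $\Sigma_t$ in a minimizer shows that $a(t)\ge0$. It also shows that $\Sigma_t$, oriented like $\Sigma$, is a leaf if $a(t)=0$. Conversely, after shrinking $U$, Lemma 7 shows that every leaf meeting $U$ is a small minimal graph, and hence some $\Sigma_t$. Replacing that leaf by $\Sigma$ in its minimizer gives $a(t)\le0$. So we can take $K=\{a=0\}$.

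Let $\hat\nu$ be the unit normal of the foliation, pointing toward increasing $t$. The first variation formula reads
$$d(\iota_{\hat\nu}\mathrm{vol})=\mathcal M(w_t)\,ds\wedge\omega=a'(t)\,dt\wedge\gamma_t .$$
Since $\int_\Sigma\dot\gamma_t=0$, Hodge theory gives a smooth family of $(n-2)$-forms $\beta_t$ on $\Sigma$ with $d_\Sigma\beta_t=\dot\gamma_t$. Define $V$ by
$$\iota_V\mathrm{vol}=\gamma_t+dt\wedge\beta_t .$$
This form is closed and positive on each $\Sigma_t$, so $V\cdot\hat\nu>0$. Also $d(a\,\iota_V\mathrm{vol})=a'\,dt\wedge\gamma_t$. Therefore
$$Y=\hat\nu-a(t)V$$
is divergence-free. Finally,
$$|Y|^2=1-a\,\big(2V\cdot\hat\nu-a|V|^2\big),$$
and the bracket is positive after shrinking $U$. ∎

**Patching near $\Lambda$.** In Lemma 8, $\partial K$ is closed and nowhere dense. So there is a compactly supported smooth function $0\le\zeta(t)\le1$ that equals $1$ near $0$ and has $\zeta'=0$ near $\partial K$. Extended by zero to $M$, it is locally constant near the topological boundary $\partial\Lambda$.

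Choose finitely many such triples $(U_i,Y_i,\zeta_i)$, $i\ge1$, so that the interiors of the sets $\{\zeta_i=1\}$ cover $\Lambda$. Put
$$Y_0=\sum_i\Big(\zeta_i\prod_{l<i}(1-\zeta_l)\Big)Y_i,\qquad f=\operatorname{div}Y_0 .$$
The coefficients are nonnegative. Their sum is at most $1$, and equals $1$ near $\Lambda$. Hence $Y_0=\nu$ on $\Lambda$ and $|Y_0|<1$ elsewhere.

Near $\partial\Lambda$ the coefficients are locally constant. In the interior of $\Lambda$, $Y_0$ agrees locally with some $Y_i$. Thus $f$ has compact support in $M\setminus\Lambda$, and its support meets only finitely many components of that set.

It remains to find, for each such component $\Omega$, a field
$$Z\in C_c^\infty(\Omega;TM)\quad\text{with}\quad\operatorname{div}Z=-f,\quad|Y_0+Z|<1\ \text{ in }\Omega.\tag{8}$$
Adding these fields to $Y_0$ then gives the required calibration.

**The boundary of $\Omega$.** Each component of $U_i\setminus\Lambda$ is a slab $\Sigma_i\times J$. If both endpoints of $J$ lie in $K_i$, the slab is an entire component of $M\setminus\Lambda$. There are at most two other slabs. So $\Omega\cap U_i$ consists of at most two slabs, and $\partial\Omega$ is a finite union of leaves.

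For $u\in BV_{\rm loc}(\Omega)$, define the anisotropic total variation
$$\Phi(u)=\int_\Omega\big(|Du|-Y_0\cdot Du\big)\in[0,\infty].$$

**Lemma 9.** *We have $\int_\Omega f=0$. Moreover, $\Phi(u)>\int_\Omega fu$ for every nonconstant $u\in BV_{\rm loc}(\Omega)$.*

*Proof.* Let $E\subset\Omega$ have locally finite perimeter in $\Omega$, with $\Phi(\chi_E)<\infty$. Since $\partial\Omega$ is a finite union of smooth closed hypersurfaces, there are $\eta_k\in C_c^\infty(\Omega)$ with $0\le\eta_k\le1$, $\eta_k\to1$ and $\int|\nabla\eta_k|\le C$. Then
$$\int\eta_k|D\chi_E|\le\Phi(\chi_E)-\int_E\operatorname{div}(\eta_kY_0)\le C'.$$
So $\eta_k\chi_E$ is bounded in $BV(M)$, and $\chi_E\in BV(M)$. Integration by parts on $M$ gives
$$\Phi(\chi_E)-\int_Ef=|D\chi_E|(\Omega)+\int_{\partial\Omega}\nu\cdot D\chi_E .$$

Choose $q$ minimizers whose supports cover $\partial\Omega$, and let $T$ be their average. It has mass $m$ and is supported in $\Lambda$. On $\partial\Omega$ we have $T=\vartheta\nu\,\mathcal H^{n-1}$ with $\vartheta\ge1/q$, and $D\chi_E=b\,\nu\,\mathcal H^{n-1}$ with $|b|\le1$. Therefore
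$$\mathbf M\big(T+\tfrac1qD\chi_E\big)=m+\tfrac1q\Big(\Phi(\chi_E)-\int_Ef\Big).$$
By Lemma 6, $\Phi(\chi_E)\ge\int_Ef$, and equality forces $D\chi_E=0$ in $\Omega$. The strict inequality is trivial when $\Phi(\chi_E)=\infty$.

The same computation gives $\mathbf M(T\pm\frac1qD\chi_\Omega)=m\mp\frac1q\int_\Omega f$. Hence $\int_\Omega f=0$.

For general $u$, the coarea and layer-cake formulas give
$$\Phi(u)=\int_{\mathbb R}\Phi(\chi_{\{u>s\}})\,ds,\qquad\int_\Omega fu=\int_{\mathbb R}\Big(\int_{\{u>s\}}f\Big)ds .$$
The last integral converges absolutely, because $f|_\Omega$ has compact support and mean zero. If $u$ is nonconstant, the inequality between the integrands is strict on a set of $s$ of positive measure. ∎

**Duality.** Give $C_c^\infty(\Omega;TM)$ the norm $\sup_\Omega|Z|/(1-|Y_0|)$, and consider its subsets
$$\mathcal O=\{Z:|Y_0+Z|<1\text{ in }\Omega\},\qquad\mathcal L=\{Z:\operatorname{div}Z=-f\}.$$
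The set $\mathcal O$ is open, convex and contains $0$. The affine space $\mathcal L$ is nonempty by de Rham's theorem, since $\Omega$ is connected and $\int_\Omega f=0$.

Suppose that they are disjoint. The Hahn–Banach theorem gives a nonzero continuous linear functional $\ell$ with
$$\sup_{\mathcal O}\ell\le\inf_{\mathcal L}\ell .$$
By continuity, $\ell$ is a vector Radon measure on $\Omega$. Being bounded below on $\mathcal L$, it annihilates all compactly supported divergence-free fields. By de Rham's theorem for currents [8], $\ell=Du$ for a nonconstant $u\in BV_{\rm loc}(\Omega)$. On $\mathcal L$, its value is $\int_\Omega fu$.

The set $\mathcal O$ contains $\eta(\xi-Y_0)$ whenever $\xi$ is a smooth field with $|\xi|<1$ and $\eta\in C_c^\infty(\Omega)$ satisfies $0\le\eta\le1$. Taking the supremum over $\xi$ and $\eta$ gives $\sup_{\mathcal O}\ell\ge\Phi(u)$. Hence $\Phi(u)\le\int_\Omega fu$, contradicting Lemma 9.

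So (8) has a solution, and (a) follows. For $n\le7$, all minimizers are smooth by (F1), (F2) and (F4). ∎

## 6. Sharpness and a local version

The following example is a geometric form of the pendulum separatrix, the standard example in weak KAM theory.

**Proposition 3.** *For every $n\ge2$, there are an analytic metric on the $n$-torus and a class of norm one that contains no $C^1$ calibration.*

*Proof.* Use coordinates $x\in\mathbb R/\pi\mathbb Z$, $y\in\mathbb R/\mathbb Z$ and $z\in(\mathbb R/\mathbb Z)^{n-2}$. Put
$$r=\sqrt{1+\sin^2x},\qquad g=dx^2+r^2dy^2+|dz|^2,\qquad e_1=\partial_x,\quad e_2=\partial_y/r.$$
The field $X=(e_1+|\sin x|\,e_2)/r$ is divergence-free, has length one, and is not $C^1$. We show that it is the only calibration in its class. This also shows that the class has norm one.

Let $Y$ be a calibration in $[X]$, and let $\bar Y$ be its average over translations in $(y,z)$. Write the $e_1$ and $e_2$ components of $\bar Y$ as $b(x)/r$ and $c(x)/r$. Since $\operatorname{div}\bar Y=0$, the function $b$ is constant. Pairing with $dx$ gives $b=1$, and hence $|c|\le|\sin x|$. Pairing with $dy$ gives
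$$\int \frac cr\,dx=\int\frac{|\sin x|}r\,dx.$$
Thus $c=|\sin x|$, and $|\bar Y|\le1$ forces $\bar Y=X$. Since $|X|=1$ and the unit ball is strictly convex, $Y=X$ almost everywhere. ∎

**Theorem 4.** *Let $\Omega\subset\mathbb R^n$ be a bounded Lipschitz domain, $2\le n\le7$, and let $Y$ be a calibration on $\Omega$. There is a locally Lipschitz calibration $X$ with the same normal trace on $\partial\Omega$ and with*
$$|\nabla X(x)|\le C_n/\operatorname{dist}(x,\partial\Omega).$$

*Proof.* For $0<\lambda<1$ and $u\in BV(\Omega)$, let $J(u)$ be the total mass of the nonnegative measure
$$\sqrt{1+|Du|^2}-\lambda\operatorname{div}(uY).$$
Like the defect, $J$ is lower semicontinuous in $L^1_{\rm loc}$. It is invariant under adding constants, and $J(u)\ge(1-\lambda)|Du|(\Omega)$. So it has a minimizer $u$.

Compactly supported variations do not change the integral of the second term. Thus $u$ locally minimizes the area functional, and is a smooth solution of (1) [14, Chapter 14]. Varying $u$ by any $v\in W^{1,1}(\Omega)$ gives
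$$\int_\Omega(X_{du}-\lambda Y)\cdot\nabla v=0.$$
By (4) and scaling, $X_{du}$ satisfies the stated gradient bound. Let $\lambda\to1$ along a subsequence. The limit $X$ satisfies the same bound, and $\int_\Omega(X-Y)\cdot\nabla v=0$ for all $v\in W^{1,1}(\Omega)$. So the normal traces agree. ∎

The objective of the dual problem in [16] depends only on the normal trace. Hence, for the isotropic least gradient problem with $n\le7$ and arbitrary $L^1$ boundary data, the field that determines all minimizers can be chosen locally Lipschitz.

## References

1. F. Auer, V. Bangert, *Differentiability of the stable norm in codimension one*, Amer. J. Math. 128 (2006); arXiv:math/0403235.
2. A. Backus, *An ∞-Laplacian for differential forms, and calibrated laminations*, arXiv:2404.02215.
3. A. Backus, *The canonical lamination calibrated by a cohomology class*, arXiv:2412.00255.
4. V. Bangert, X. Cui, *Calibrations and laminations*, Math. Proc. Cambridge Philos. Soc. 162 (2017).
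5. P. Bernard, *Existence of $C^{1,1}$ critical sub-solutions of the Hamilton–Jacobi equation on compact manifolds*, Ann. Sci. École Norm. Sup. 40 (2007).
6. E. Bombieri, E. De Giorgi, M. Miranda, *Una maggiorazione a priori relativa alle ipersuperfici minimali non parametriche*, Arch. Rational Mech. Anal. 32 (1969).
7. E. Bombieri, E. Giusti, *Harnack's inequality for elliptic differential equations on minimal surfaces*, Invent. Math. 15 (1972).
8. G. de Rham, *Differentiable Manifolds*, Springer, 1984.
9. A. Chambolle, M. Goldman, M. Novaga, *Fine properties of the subdifferential for a class of one-homogeneous functionals*, arXiv:1210.8168.
10. O. Chodosh, C. Mantoulidis, F. Schulze, *Improved generic regularity of codimension-1 minimizing integral currents*, Ars Inven. Anal. (2024).
11. H. Federer, *Geometric Measure Theory*, Springer, 1969. See also L. Simon, *Lectures on Geometric Measure Theory*, ANU, 1983.
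12. A. Fathi, A. Siconolfi, *Existence of $C^1$ critical subsolutions of the Hamilton–Jacobi equation*, Invent. Math. 155 (2004).
13. H. Federer, *Real flat chains, cochains and variational problems*, Indiana Univ. Math. J. 24 (1974).
14. E. Giusti, *Minimal Surfaces and Functions of Bounded Variation*, Birkhäuser, 1984.
15. Z. Liu, *Homologically area-minimizing surfaces that cannot be calibrated*, arXiv:2310.19860.
16. A. Moradifam, *Existence and structure of minimizers of least gradient problems*, arXiv:1612.08400.
17. L. Simon, *Remarks on curvature estimates for minimal hypersurfaces*, Duke Math. J. 43 (1976).
18. L. Simon, *A strict maximum principle for area minimizing hypersurfaces*, J. Differential Geom. 26 (1987).
19. B. Solomon, *On foliations of $\mathbb R^{n+1}$ by minimal hypersurfaces*, Comment. Math. Helv. 61 (1986).
20. J. Spruck, *Interior gradient estimates and existence theorems for constant mean curvature graphs in $M^n\times\mathbb R$*, Pure Appl. Math. Q. 3 (2007).
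21. Y. Zhang, *On extending calibration pairs*, arXiv:1511.03953.
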